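# Sum-of-squares lower bounds at the spectral threshold for planted affine planes and non-Gaussian component analysis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $x_1,\dots,x_n$ be random Gaussian or Boolean vectors in $\mathbb R^d$. We prove that degree-$2D$ sum-of-squares (SoS) cannot refute the system $\langle x_i,v\rangle^2=1$, $v\in\{\pm d^{-1/2}\}^d$, when $n\le d^2/(D\log d)^{O(1)}$. This proves the planted affine planes conjecture of Ghosh, Jeronimo, Jones, Potechin and Rajendran, who reached $n\le d^{3/2-\varepsilon}$. For non-Gaussian component analysis with $k-1$ matching moments and $d^{(1-\varepsilon)k/2}$ samples, we raise the SoS degree lower bound from about $\sqrt{\log d}$ to $d^{\Omega(\varepsilon)}$. The proof uses no graph matrices. A harmonic decomposition of the likelihood ratio gives an approximate inverse of the pseudo-calibrated moment matrix, and positivity follows by continuity.

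## 1. Results

Let $x_1,\dots,x_n$ be independent, and either $N(0,I_d)$ (the *Gaussian model*) or uniform on $\{\pm1\}^d$ (the *Boolean model*). The unknown direction is $v=s/\sqrt d$ with $s\in\{\pm1\}^d$. Put
$$u_i=x_i/\sqrt d,\qquad w_i=\langle x_i,v\rangle=\langle u_i,s\rangle .$$

Let $V_j\subset L^2(\{\pm1\}^d)$ be the space of polynomials in $s$ of degree at most $j$. A *pseudo-expectation of degree $2D$* is a linear functional $\tilde{\mathbb E}$ on $V_{2D}$ with $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}f^2\ge0$ for $f\in V_D$. It *satisfies* $p(w_i)=0$ if $\tilde{\mathbb E}[p(w_i)f]=0$ for all $f\in V_{2D-\deg p}$. Its existence rules out a degree-$2D$ SoS refutation of these equations. All limits are taken as $d\to\infty$.

### Previous results

**Planted affine planes** is the problem of refuting $w_1^2=\dots=w_n^2=1$. Ghosh, Jeronimo, Jones, Potechin and Rajendran [2] proved, in both models, that SoS of degree $d^{\Omega(\varepsilon)}$ fails for $n\le d^{3/2-\varepsilon}$. They deduced a lower bound for certifying that a random subspace of $\mathbb R^n$ of dimension $n^{2/3+\varepsilon}$ contains no Boolean vector. They conjectured that the right exponents are $2-\varepsilon$ and $1/2+\varepsilon$ ([2, §8], [3, §8.2.2]).

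To my knowledge, the exponent 2 has been reached only at SoS degree two, in work on ellipsoid fitting [5]. The sharp threshold $d^2/4$ for that problem was proved in 2026, in [6] and in concurrent work.

**Non-Gaussian component analysis** (NGCA) concerns directions along which the samples have a law $A$ that matches the first $k-1$ Gaussian moments. Diakonikolas, Karmalkar, Pang and Potechin [4] proved that the pseudo-calibrated moment matrix is positive for $n\le d^{(1-\varepsilon)k/2}$, up to degree $o(\sqrt{\varepsilon\log d/\log\log d})$. They assume $k\le(\log d)^{O(1)}$, moment bounds on $A$, and a non-degeneracy condition that excludes planted affine planes. I know of no later improvement.

### New results

**Theorem 1.** There is an absolute constant $C$ such that, in both models, if $n\le d^2/(D\log d)^C$, then with probability $1-o(1)$ some pseudo-expectation of degree $2D$ satisfies $w_i^2=1$ for all $i$.

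For $n\le d^{2-\varepsilon}$ this gives degree $d^{\Omega(\varepsilon)}$. In the Gaussian model, $w$ lies in the column span of an $n\times d$ Gaussian matrix. So the theorem also covers random subspaces of dimension $d\ge n^{1/2+\varepsilon}$, and both conjectures follow. The exponent 2 is optimal: for $n>d(d+1)/2$ Gaussian samples, the linearized equations are almost surely inconsistent.

To state the general results, let $\nu$ be the law of $w_i$ for fixed $s$. It is the standard Gaussian or the normalized binomial law. Let $h_0,h_1,\dots$ be its orthonormal polynomials, and write $h_\alpha(w)=\prod_i h_{\alpha_i}(w_i)$.

Let $k\ge2$ and $B\ge1$. Assume that $A$ has the same first $k-1$ moments as $\nu$, and that $\Pr_A[|y|>t]\le2e^{-t/B}$ for all $t$. Set
$$\lambda=\lceil kBD\log d\rceil,\qquad T=\lambda^{10},\qquad m=20kT .$$
Let $\mathcal A$ be the set of $\alpha\in\mathbb N^n$ with $|\alpha|\le m$ and $|\operatorname{supp}\alpha|\le T$. The *pseudo-calibrated functional* [7] is
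$$\mathcal L_A[f]=\sum_{\alpha\in\mathcal A}\Big(\prod_i\mathbb E_Ah_{\alpha_i}\Big)\,\mathbb E_s[f\,h_\alpha(w)].$$
Its moment matrix $M_A$ is the symmetric operator on $V_D$ with $\langle f,M_Af\rangle=\mathcal L_A[f^2]$. Our sample-size condition is
$$1\le n\le(d/\lambda^C)^{k/2}.\tag{1}$$

**Theorem 2.** There is an absolute constant $C$ such that (1) implies the following in both models.

(a) $\mathcal L_A[1]\to1$ in probability, and $M_A\succeq-2e^{-\lambda^7}I$ with probability at least $1-e^{-\lambda^4}$.

(b) If $\mathbb E_Ap^2\ge d^{-D}\,\mathbb E_\nu p^2$ for all $p$ of degree at most $D$, then $M_A\succ0$ with probability at least $1-e^{-\lambda^4}$.

(c) Without the hypothesis of (b), there is an event $\mathcal E$ of probability $1-o(1)$, and on it a pseudo-expectation $\tilde{\mathbb E}$ of degree $2D$, such that every polynomial $F$ on $\mathbb R^n$ of degree at most $D$ satisfies
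$$\mathbb E_x\big[1_{\mathcal E}\,\tilde{\mathbb E}F(w)^2\big]\le2\,\mathbb E_{A^{\otimes n}}F^2+e^{-\lambda}\,\mathbb E_{\nu^{\otimes n}}F^2 .$$

For $n\le d^{(1-\varepsilon)k/2}$, all of $D,k,B$ may be as large as $d^{\Omega(\varepsilon)}$. Part (b) is the conclusion of [4] at polynomial degree, with a tail bound in place of their moment bounds. Taking $F=\frac1n\sum_ip(y_i)-\mathbb E_Ap$ in (c) shows that the empirical moments along $v$ match those of $A$ up to $O(n^{-1/2})$, in pseudo-mean-square. The exponent $k/2$ is optimal when the $k$-th moments differ by a constant, since a spectral method then succeeds above it (see [4]).

**Theorem 3.** Suppose in addition that $A$ is a fixed law with $q$ atoms, and let $p$ be the monic degree-$q$ polynomial vanishing on them. There is $C=C(A)$ such that, under (1), with probability $1-o(1)$ some pseudo-expectation of degree $2D$ satisfies $p(w_i)=0$ for all $i$.

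Theorem 1 is the case $A=\mathrm{Unif}\{\pm1\}$, $k=4$. We do not optimize the power of $D$. These are statements about SoS only: lattice methods solve the noiseless planted search problem [8].

### Method

Latourelle-Vigeant and Misiakiewicz [1] split the likelihood ratio of an equivariant problem into harmonic components. They use Schur orthogonality to charge a component of degree $\ell$ a factor $d^{-\ell/2}$. This bounds scalar quantities and gives statistical-query and low-degree lower bounds. They do not consider SoS.

We apply this idea, for the group of sign changes, to the *operator* of multiplication by the likelihood ratio. For weak signals it shows that the *inverse* of the moment matrix has a rapidly decaying expansion in the samples (§3). We extrapolate this along a path from $\nu$ to $A$ (§§4–6). The moment matrix starts at the identity and stays invertible almost to the end of the path, so it stays positive.

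Several tools are borrowed:

- The representation in §3 is modelled on Belavkin's triangular representation of the Itô algebra [9].
- The dual functions in §4 are the pattern functions of quantum tomography [10].
- Section 5 uses harmonic polynomials as on the Boolean slice [11].
- The extrapolation is in the spirit of the polynomial method [12].
- Enforcing exact constraints by a final projection follows [2].

## 2. Conventions and the harmonic estimate

Constants in $O(\cdot)$ are absolute, except that in §8 they may depend on $A$. They never depend on $C$, which is chosen last. By (1), $d\ge\lambda^C$, so any factor $\lambda^{O(1)}$ can be made smaller than any fixed positive power of $d$. Set
$$\delta=\lambda^{-C/4}\ge d^{-1/4},\qquad L=m^3,\qquad\theta=(d/8LT)^{1/4}.$$
Then
$$4n\le d^{k/2},\qquad n(2/\theta^2)^k\le(\lambda^{O(1)}\delta)^{2k}.\tag{2}$$

Let $P$ be the orthogonal projection onto $V_D$. Matrices are written in the basis of characters $\chi_U$, $U\subseteq[d]$, and $U+U'$ denotes symmetric difference. We write $\|\cdot\|$ for the operator norm and $\|F\|_2=(\mathbb E_x\|F\|^2)^{1/2}$. Passing from entrywise bounds to norm bounds costs a factor $d^{O(D)}=e^{O(\lambda)}$.

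For a family $F=(F(S))_{S\subseteq[n]}$ in which $F(S)$ depends only on the samples in $S$, put
$$\Delta F(S)=\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}F(S'),\qquad F_{r,W}=\sum_{S\subseteq W,\ |S|=r}\Delta F(S).$$

The polynomials $h_\ell$ satisfy $yh_\ell=\bar b_{\ell+1}^{1/2}h_{\ell+1}+\bar b_\ell^{1/2}h_{\ell-1}$. Here $\bar b_\ell=\ell$ in the Gaussian model and $\bar b_\ell=\ell(d-\ell+1)/d$ in the Boolean model. For $1\le\ell\le d$ we have $1\le\bar b_\ell\le\ell$. Hence $h_\ell$ has leading coefficient at most 1, and its zeros lie in $[-2\sqrt\ell,2\sqrt\ell]$.

For a multi-index $\alpha$, define a random set $Z_\alpha$ as follows. Independently for each $i$, draw $\alpha_i$ uniform elements of $[d]$, with replacement in the Gaussian model and without replacement in the Boolean model. Let $Z_\alpha$ be the set of elements drawn an odd number of times in total.

**Lemma 4.** Let $c_{\alpha,U}=\mathbb E_s[\chi_Uh_\alpha(w)]$. Then
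$$\mathbb E_x[c_{\alpha,U}\,c_{\beta,U'}]=1_{\{\alpha=\beta,\ U=U'\}}\Pr[Z_\alpha=U].\tag{3}$$
If $|U|,|\alpha|\le2LT$, then
$$\mathbb E\,\theta^{2|U|-2|U+Z_\alpha|}\le(2/\theta^2)^{|\alpha|},\quad\text{and hence}\quad\Pr[Z_\alpha=U]\le(2/\theta^2)^{|\alpha|}.\tag{4}$$

*Proof.* For one sample,
$$\mathbb E_x[h_\ell(w(s))\,h_{\ell'}(w(s'))]=1_{\{\ell=\ell'\}}\,\mathbb E\chi_{Z_\ell}(ss').$$
In the Gaussian model, both sides equal $1_{\{\ell=\ell'\}}(\langle s,s'\rangle/d)^\ell$. In the Boolean model, use $h_\ell(w)=\binom d\ell^{-1/2}\sum_{|U|=\ell}\chi_U(s)\chi_U(x)$. Multiplying over samples and taking Fourier coefficients in $s,s'$ gives (3).

For (4), add the draws to $U$ one at a time. The current set has size at most $4LT$, and each draw is uniform on at least $d/2$ elements. So each step lowers the size by one with probability at most $\theta^{-4}$, and otherwise raises it by one. Each step therefore multiplies the expectation by at most $\theta^{-2}+\theta^2\theta^{-4}$. ∎

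Call $\alpha$ *admissible* if its nonzero entries are at least $k$. By (2) and a geometric sum,
$$\sum_{\alpha\text{ admissible},\ |\operatorname{supp}\alpha|=r}\lambda^{O(|\alpha|)}(2/\theta^2)^{|\alpha|}\le(\lambda^{O(1)}\delta)^{2kr}.\tag{5}$$

## 3. The inverse moment matrix for a weak signal

Write $\hat\psi(\ell)=\mathbb E_\nu[\psi h_\ell]$. Call $\psi:\mathbb R\to\mathbb R$ *weak* if
$$\|\psi\|_\infty\le\eta:=\frac1{20T},\qquad\hat\psi(\ell)=0\ \text{ for }\ell<k,\qquad\sum_{\ell>L}\hat\psi(\ell)^2\le d^{-2m}.$$
For $|S|\le T$, define operators on $V_D$ by
$$M_\psi(S)=P\prod_{i\in S}(1+\psi(w_i))\,P,\qquad N(S)=M_\psi(S)^{-1}.$$
For every value of the samples, $\|N(S)\|\le2$.

**Proposition 5.** If $\psi$ is weak, $r\le T$ and $W\subseteq[n]$, then $\|N_{r,W}\|_2\le d^{O(D)}(\lambda^{O(1)}\delta)^{kr}$.

*Proof.* **Step 1: a multiplicative representation.** Consider the samples $1,\dots,r$. Let $L^2_x$ be the $L^2$ space of one sample, and put $\rho=(\theta/\sqrt2)^k$. Define maps between $L_x^2$ and $\mathbb R\oplus L^2_x\oplus\mathbb R$ by
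$$\iota f=(\rho\,\mathbb Ef,\ f,\ 0),\qquad\iota'(a,f,c)=f+\rho c .$$
Then $\iota'\iota=I$. For a bounded operator-valued family $(F(S))_{S\subseteq[r]}$, let $F(S)$ act by multiplication in the variables $x_S$, and put
$$\pi(F)=\sum_S(I-\iota\iota')^{\otimes S^c}\otimes\iota^{\otimes S}F(S)\,\iota'^{\otimes S}=\sum_SI^{\otimes S^c}\otimes\iota^{\otimes S}\Delta F(S)\,\iota'^{\otimes S}.$$
The second form follows by expanding the first.

The operator $I-\iota\iota'$ is idempotent, and $(I-\iota\iota')\iota=0$ and $\iota'(I-\iota\iota')=0$. So the first form gives $\pi(FF')=\pi(F)\pi(F')$, where $(FF')(S)=F(S)F'(S)$. The second form gives $\pi(I)=I$. Hence $\pi(N)=\pi(M_\psi)^{-1}$.

Fix $J\subseteq[r]$, and apply $\pi(F)$ to $(0,0,1)^{\otimes r}\otimes\chi_U$. Read off the middle summand for $i\in J$ and the first summand for $i\notin J$. In the second form, only $S=[r]$ contributes. So every entry $e$ of $\Delta F([r])$ satisfies
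$$\big\|\mathbb E[e\mid x_J]\big\|_2\le\rho^{-(2r-|J|)}\,\|\pi(F)\|.\tag{6}$$

**Step 2: factorization.** For fixed $s$, regard $\psi_i=\psi(w_i)$ as an element of $L_x^2$. Since $\mathbb E_x\psi_i=0$,
$$I+\iota\psi_i\iota'=\begin{pmatrix}1&0&0\\0&I&\rho|\psi_i\rangle\\0&0&1\end{pmatrix}\begin{pmatrix}1&0&0\\0&1+\psi_i&0\\0&0&1\end{pmatrix}\begin{pmatrix}1&\rho\langle\psi_i|&0\\0&I&0\\0&0&1\end{pmatrix}.$$
Let $X,Y,X'$ be the tensor products over $i\le r$ of the three factors, acting pointwise in $s$. Then
$$\pi(M_\psi)=PXYX'P,\qquad\|Y-I\|\le(1+\eta)^r-1\le\tfrac19 .$$

**Step 3: a weighted bound.** Let $\Omega\chi_U=\theta^{\max(D-|U|,0)}\chi_U$. We claim that
$$\|\Omega P(X-I)\Omega^{-1}\|\le\tfrac1{10}.\tag{7}$$
Expanding the tensor product bounds the left side by $\sum_{\emptyset\ne S\subseteq[r]}\rho^{|S|}\|\Phi_S\|$. Here
$$\Phi_Sf=\Omega P\Big[\prod_{i\in S}\psi(w_i)\,\Omega^{-1}f\Big]$$
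is a map from $L^2(s)$ to $L^2(s,x_S)$. By (3), the vectors $\Phi_S\chi_U$ are mutually orthogonal, and
$$\|\Phi_S\chi_U\|^2=\sum_{\alpha\in\mathbb N^S}\prod_{i\in S}\hat\psi(\alpha_i)^2\ \mathbb E\Big[1_{\{|U+Z_\alpha|\le D\}}\,\theta^{2(D-|U+Z_\alpha|)-2\max(D-|U|,0)}\Big].$$

The terms with some $\alpha_i>L$ total at most $\theta^{2D}Td^{-2m}$. The other terms vanish unless $|U|\le D+LT$ and $|\alpha|\ge k|S|$. Their exponent of $\theta$ is at most $2|U|-2|U+Z_\alpha|$, so by (4) they total at most $(\eta/\rho)^{2|S|}$. The left side of (7) is therefore at most
$$(1+\eta)^r-1+(2\rho)^T\theta^D\sqrt T\,d^{-m}\le\tfrac1{10}.$$

**Step 4: inversion.** Let $X_0=PXP$, acting on the range of $P$. By (7), $\Omega X_0\Omega^{-1}$ is within $1/10$ of the identity, so $\|X_0^{-1}\|\le\frac{10}9\theta^D$. Moreover $PX=X_0(P+E)$, where
$$E=\Omega^{-1}\,(\Omega X_0\Omega^{-1})^{-1}\,\Omega P(X-I)(I-P).$$
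Now $\|\Omega^{-1}\|\le1$, and $\Omega$ is the identity on the range of $I-P$. So (7) gives $\|E\|\le1/9$.

The adjoint of $X'$ is $X$ with the two scalar summands exchanged. Hence $X'P=(P+E')X_0'$ with the same bounds, and
$$\pi(M_\psi)=X_0\,(P+E)Y(P+E')\,X_0'.$$
The middle product is within $(10/9)^3-1<1/2$ of $P$. Thus $\|\pi(N)\|\le3\theta^{2D}$.

**Step 5: summation.** Let $e_S$ be a fixed entry of $\Delta N(S)$, where $|S|=r$. If $S\cap S'=J$, then
$$\mathbb E[e_Se_{S'}]=\mathbb E\big[\mathbb E[e_S\mid x_J]\ \mathbb E[e_{S'}\mid x_J]\big].$$
There are at most $n^{2r-j}$ pairs $(S,S')$ with $|J|=j$. By (6),
$$\mathbb E\Big(\sum_Se_S\Big)^2\le9\theta^{4D}\sum_{j=0}^r(n/\rho^2)^{2r-j}\le18\,\theta^{4D}(n/\rho^2)^r .$$
Now apply (2). ∎

## 4. A path from $\nu$ to $A$

In §§4–6 we assume only that $A$ matches $k-1$ moments of $\nu$ and is supported in $[-\lambda^{10},\lambda^{10}]$.

The monic orthogonal polynomials of $A$ satisfy $p_{j+1}=(y-a_j)p_j-b_jp_{j-1}$, with $|a_j|\le\lambda^{10}$ and $0<b_j\le\lambda^{20}$. If $A$ has exactly $q$ atoms, this defines the coefficients for $j<q$. We then set $b_q=0$, $a_j=0$ for $j\ge q$, and $b_j=\bar b_j$ for $j>q$.

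For $z\in\mathbb C$, put
$$a_j(z)=za_j,\qquad b_j(z)=(1-z)\bar b_j+zb_j .$$
Let $p_j^z$ be the monic polynomials with these recurrence coefficients. For a polynomial $f$, let $\mathbb E_zf$ be the coefficient of $p_0^z$ when $f$ is expanded in this basis. The recurrence gives
$$\mathbb E_z[p_i^zp_j^z]=1_{\{i=j\}}\,b_1(z)\cdots b_j(z).$$
We have $\mathbb E_0=\mathbb E_\nu$ and $\mathbb E_1=\mathbb E_A$. We extend $p^z_j$ and $\mathbb E_z$ to several variables by taking products.

The first $j$ moments determine, and are determined by, the first $j$ terms of the sequence $a_0,b_1,a_1,b_2,\dots$, as long as no earlier $b_i$ vanishes. If $A$ has $q$ atoms, then $k\le2q$, because $\mathbb E_Ap_q^2=0<\mathbb E_\nu p_q^2$. So the first $k-1$ terms of the sequence do not depend on $z$. Consequently $\xi_\alpha(z):=\mathbb E_zh_\alpha$ vanishes unless $\alpha$ is admissible.

In the basis $p^z_j$, multiplication by $y$ is tridiagonal. In degrees $O(m)$ its entries are at most $\lambda^{O(1)}(1+|z|)$. Factoring $h_\mu$ into linear factors gives, in these degrees,
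$$\big\|\text{matrix of multiplication by }h_\mu\text{ in the basis }(p^z_\alpha)\big\|\le\big(\lambda^{O(1)}(1+|z|)\big)^{|\mu|}.\tag{8}$$
In particular, $|\xi_\alpha(z)|\le\lambda^{O(|\alpha|)}$ for $|z|\le2$ and $|\alpha|\le m$.

**Lemma 6.** There is $z_0\in[\lambda^{-O(1)},1]$ such that, for every $z\in[0,z_0]$, some weak $\psi$ has $\hat\psi(\ell)=\xi_\ell(z)$ for $1\le\ell\le m$.

*Proof.* **Dual functions.** Put $\phi_{2\ell}=h_\ell^2$ and $\phi_{2\ell+1}=h_\ell h_{\ell+1}$. For $0\le j,l\le m$, let
$$f_j(t)=\mathbb E_\nu[\phi_j(y)e^{ity}],\qquad\Gamma_{jl}=\int_{|t|\le10m}f_j(t)\overline{f_l(t)}\,|t|\,dt .$$
Then $|f_j|\le1$, and $\Gamma$ is real and symmetric. We claim that $\Gamma\succeq I/2$.

In the Gaussian model, the classical formulas in terms of Laguerre polynomials are
$$f_{2\ell}(t)=e^{-t^2/2}\,\mathrm{Lag}^{(0)}_\ell(t^2),\qquad f_{2\ell+1}(t)=\frac{it\,e^{-t^2/2}}{\sqrt{\ell+1}}\,\mathrm{Lag}^{(1)}_\ell(t^2).$$
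By parity and Laguerre orthogonality, these functions are orthonormal in $L^2(\mathbb R,|t|\,dt)$. The Laguerre recurrence gives $\int t^2|f_j|^2|t|\,dt=j+1$. So $I-\Gamma$ is positive semidefinite, with trace at most $(m+1)^2/(10m)^2<1/10$.

In either model, $f_j(t)$ is an entry of $e^{itJ}$, where $J$ is the Jacobi matrix of $\nu$. Truncate $J$ to the indices at most $m+L$. This does not change the Taylor terms of $f_j$ of order at most $L$. For $|t|\le10m$, a term of order $l>L$ is at most $(20m\sqrt{m+l})^l/l!\le2^{-l}$, before or after truncation. The truncated matrices of the two models differ in norm by at most $\lambda^{O(1)}/d$. So the two versions of $f_j$ differ by at most $\lambda^{O(1)}/d+4\cdot2^{-L}$. This proves the claim in the Boolean model too.

For $c\in\mathbb R^{m+1}$, define the real function
$$\psi_c(y)=\sum_l(\Gamma^{-1}c)_l\int_{|t|\le10m}\overline{f_l(t)}\,e^{ity}\,|t|\,dt .$$
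It satisfies $\mathbb E_\nu[\psi_c\phi_j]=c_j$. It is a superposition of the functions $e^{ity}$, $|t|\le10m$, of total variation at most $\Lambda\|c\|_\infty$, where $\Lambda=O(m^3)$.

The squared moduli of the $h_\ell$-coefficients of $e^{ity}$ form a Poisson$(t^2)$ law or a Binomial$(d,\sin^2(t/\sqrt d))$ law, according to the model. Their mass above $L$ is at most $(10m)^{2L}/L!\le d^{-2m}$. So $\psi_c$ meets the first and third conditions of weakness whenever $\Lambda\|c\|_\infty\le\eta$.

**A fixed point.** Suppose $\|\psi\|_\infty\le1/2$. Let $\tilde h_\ell$ be $h_\ell$ minus its projection in $L^2((1+\psi)\nu)$ onto the polynomials of lower degree. Put
$$\Theta_{2\ell}(\psi)=\mathbb E_\nu[(1+\psi)\tilde h_\ell^2]-1,\qquad\Theta_{2\ell+1}(\psi)=-\mathbb E_\nu[\tilde h_{\ell+1}h_\ell].$$
The matrix $Q=(\mathbb E_\nu[\psi h_ih_j])_{i,j}$ has norm at most $\|\psi\|_\infty$. The projection has coefficient vector $(I+Q_{<\ell,<\ell})^{-1}Q_{<\ell,\ell}$. Hence
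$$|\Theta_j(\psi)-\mathbb E_\nu[\psi\phi_j]|\le2\|\psi\|_\infty^2 .$$

Define targets
$$\tau_{2\ell}=\prod_{j=1}^\ell\frac{b_j(z)}{\bar b_j}-1,\qquad\tau_{2\ell+1}=\frac{a_0(z)+\dots+a_\ell(z)}{\bar b_{\ell+1}^{1/2}} .$$
The monic orthogonal polynomial of degree $\ell$ of a probability law has squared norm $b_1\cdots b_\ell$ and second coefficient $-(a_0+\dots+a_{\ell-1})$. So if $\Theta_j(\psi)=\tau_j$ for $0\le j\le m$, then $(1+\psi)\nu$ is a probability law with the same first $m$ moments as $\mathbb E_z$.

For a suitable $z_0\ge\lambda^{-O(1)}$ and all $z\in[0,z_0]$, we have $\|\tau\|_\infty\le\min\{1/(8\Lambda^2),\,\eta/(2\Lambda)\}$. The continuous map $c\mapsto\tau+c-\Theta(\psi_c)$ then sends the cube $\|c\|_\infty\le2\|\tau\|_\infty$ into itself. By Brouwer's theorem it has a fixed point $c$. The function $\psi_c$ has the required coefficients. These vanish below degree $k$, so $\psi_c$ is weak. ∎

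## 5. Few samples, arbitrary signal strength

Let $\mathcal G$ be the event that all the numbers $|\langle u_i,u_j\rangle-1_{\{i=j\}}|$ and $|u_{ia}|$ are at most $\lambda^5/\sqrt d$. Bernstein's inequality and a union bound give $\Pr[\mathcal G^c]\le e^{-\lambda^9}$. In this section we work on $\mathcal G$, fix $S$ with $|S|\le T$, and take all multi-indices in $\mathbb N^S$. Put
$$M^z(S)=P\sum_{|\alpha|\le m}\xi_\alpha(z)h_\alpha(w)\,P,\qquad g(z)=\prod_{j=1}^Db_j(z)^D .$$

Let $\partial_a$ be the derivative in $s_a$ on multilinear polynomials, and let $\partial_u=\sum_au_a\partial_a$. By Cauchy–Schwarz, $\|\partial_u\|\le|u|\sqrt j$ on $V_j$. Multiplication by $w_i$ equals $\partial_{u_i}+\partial_{u_i}^*$.

Let $\mathcal H_j$ be the space of homogeneous multilinear polynomials of degree $j$ that are killed by $\partial_{u_i}$ for all $i\in S$. Put $\mathcal H=\bigoplus_{j\le D}\mathcal H_j$. Let $G_\mu$ be the compression to $\mathcal H$ of multiplication by $h_\mu(w)$.

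**Lemma 7.** $\|G_\mu\|\le d^{-|\mu|/7}$ for $|\mu|\le2m$.

*Proof.* On the support of $\nu$ we have the generating function
$$\sum_\ell\kappa_\ell h_\ell(y)t^\ell=e^{t'y}\big/\mathbb E_\nu e^{t'y}.$$
In the Gaussian model, $t'=t$ and $\kappa_\ell^2=1/\ell!$. In the Boolean model, $t'=\sqrt d\operatorname{artanh}(t/\sqrt d)$ and $\kappa_\ell^2=\binom d\ell d^{-\ell}$. In both, $\kappa_\ell\ge\ell^{-\ell/2}$.

Take complex $t_i$ with $|t_i|\le d^{1/6}$ for $i\in S$. Put $\zeta=\sum_it_i'u_i$ and $\tau_a=\tanh\zeta_a$. Then $|\zeta_a|\le\lambda^{O(1)}d^{-1/3}$ and $\sum_a\zeta_a^2=\sum_it_i'^2+o(1)$. Since $\log\cosh\zeta_a=\zeta_a^2/2+O(|\zeta_a|^4)$, we get
$$\prod_a\cosh\zeta_a=(1+o(1))\prod_i\mathbb E_\nu e^{t_i'y}.$$

For multilinear $\varphi,\varphi'$, Parseval's identity for the product law with means $\tau_a$ gives
$$\mathbb E_s[\varphi\varphi'e^{\langle\zeta,s\rangle}]=\prod_a\cosh\zeta_a\ \sum_U\prod_{a\in U}(1-\tau_a^2)\ \widehat{e^{\partial_\tau}\varphi}(U)\ \widehat{e^{\partial_\tau}\varphi'}(U).$$
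This extends from real to complex $\zeta$ by analyticity.

If $\varphi\in\mathcal H$, then $\partial_\zeta\varphi=0$, so $e^{\partial_\tau}\varphi=e^{\partial_{\tau-\zeta}}\varphi$. On $V_D$ we have $\|\partial_{\tau-\zeta}\|\le\lambda^{O(1)}d^{-1/2}$. Also $\prod_{a\in U}(1-\tau_a^2)=1+o(1)$ for $|U|\le D$. Therefore
$$\Big\|\sum_\mu t^\mu\,G_\mu\prod_i\kappa_{\mu_i}\Big\|\le2 .$$
Cauchy's estimate gives $\|G_\mu\|\le2(\sqrt{2m}\,d^{-1/6})^{|\mu|}$, which suffices for $\mu\ne0$. Finally, $G_0=I$. ∎

Let $\mathcal W=\bigoplus_{|\alpha|+j\le D}e_\alpha\otimes\mathcal H_j$, where the $e_\alpha$ are orthonormal. Define $\Psi_z:\mathcal W\to V_D$ and a diagonal operator $H_z$ on $\mathcal W$ by
$$\Psi_z(e_\alpha\otimes\varphi)=p^z_\alpha(w)\,\varphi,\qquad H_z(e_\alpha\otimes\varphi)=\mathbb E_z[(p_\alpha^z)^2]\ e_\alpha\otimes\varphi .$$
Each $b_j(z)$ occurs at most $D$ times in an entry of $H_z$. So $g(z)H_z^{-1}$ is a polynomial in $z$.

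Let $J_\mu(z)$ be the matrix in (8). Let $\Xi_z$ be the compression to $\mathcal W$ of $\sum_{0<|\mu|\le m-2D}J_\mu(z)\otimes G_\mu$. For $|z|\le d^{1/8}$, (8) and Lemma 7 give
$$\|\Xi_z\|\le\sum_{j\ge1}(\lambda^{O(1)}d^{1/8-1/7})^j\le\tfrac12 .$$
We may therefore define, with transposes taken without conjugation,
$$K^z(S)=\Psi_z\ g(z)H_z^{-1}\ (I+\Xi_z^{\mathsf T})^{-1}\ \Psi_z^{\mathsf T}.\tag{9}$$

**Lemma 8.** On $|z|\le d^{1/8}$, the matrix $K^z(S)$ is holomorphic and has norm at most $d^{O(D^2)}$. For $|z|\le2$,
$$\|K^z(S)M^z(S)-g(z)I\|\le d^{-m/9}.$$

*Proof.* The first claim follows from $\|\Psi_z\|\le d^{O(D)}$ and $\|g(z)H_z^{-1}\|\le d^{O(D^2)}$.

Let $|z|\le2$. Expanding in the basis $h_\mu$, the $(\beta,\alpha)$ block of $\Psi_z^{\mathsf T}M^z(S)\Psi_z$ is the appropriate compression of
$$\sum_{|\mu|\le m+2D}G_\mu\sum_{|\gamma|\le m}\xi_\gamma(z)\,\mathbb E_\nu[p_\beta^zp_\alpha^zh_\mu h_\gamma].$$
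If $|\mu|\le m-2D$, the inner sum equals $\mathbb E_z[p_\beta^zp_\alpha^zh_\mu]=\mathbb E_z[(p_\beta^z)^2]\,J_\mu(z)_{\beta\alpha}$. So these terms sum to the symmetric matrix $H_z(I+\Xi_z)=(I+\Xi_z^{\mathsf T})H_z$. By (8) and Lemma 7, the other terms have total norm at most $\lambda^{O(m)}d^{-(m-2D)/7}$. Thus
$$\|\Psi_z^{\mathsf T}M^z(S)\Psi_z-(I+\Xi_z^{\mathsf T})H_z\|\le d^{-m/8}.\tag{10}$$
It follows that $\|(K^z(S)M^z(S)-g(z)I)\Psi_z\|\le d^{O(D^2)}d^{-m/8}$.

It remains to invert $\Psi_z$. Among homogeneous polynomials of degree $j$, the orthogonal complement of $\mathcal H_j$ is spanned by the ranges of the $\partial_{u_i}^*$, $i\in S$. So
$$V_j=\mathcal H_j+\sum_{i\in S}w_iV_{j-1}+V_{j-1},$$
and by induction $\Psi_0$ is onto. Since $M^0(S)=I$ and $H_0\succeq I$, (10) shows that $\Psi_0$ is invertible with $\|\Psi_0^{-1}\|\le2$. The change from the basis $p^0_\alpha$ to the basis $p^z_\alpha$ preserves $\mathcal W$, and by (8) it has norm at most $\lambda^{O(D)}$. Hence $\|\Psi_z^{-1}\|\le\lambda^{O(D)}$, which completes the proof. ∎

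## 6. An approximate inverse for all samples

Define
$$M^z=\sum_{|S|\le T}\Delta M^z(S),\qquad K^z=\sum_{|S|\le T}\Delta K^z(S),$$
where $K^z(S)=0$ off $\mathcal G$. The matrix $\Delta M^z(S)$ collects the terms with $\operatorname{supp}\alpha=S$. So $M^0=I$ and $M^1=M_A$. By (3)–(5),
$$\|M^z_{r,W}\|_2\le d^{O(D)}(\lambda^{O(1)}\delta)^{kr}\qquad(|z|\le2).\tag{11}$$

**Lemma 9.** Let $F$ take values in a Banach space, with $\|F\|\le\epsilon$ on $[0,z_0]$, where $0<z_0\le1$. Let $j\ge1$ be an integer.

(a) If $F$ is a polynomial of degree at most $j$, then its values on $|z|\le2$ and its coefficients have norm at most $\epsilon(17/z_0)^j$.

(b) If $F$ is holomorphic with $\|F\|\le\epsilon R^j$ on $|z|\le R$, where $R\ge4$, then $\|F\|\le2\epsilon(17/z_0)^j$ on $|z|\le2$.

*Proof.* (a) Interpolate at the points $iz_0/j$, $0\le i\le j$. On $|z|\le2$, the moduli of the Lagrange basis polynomials sum to at most $(3j/z_0)^j2^j/j!\le(17/z_0)^j$. Cauchy's estimate then bounds the coefficients.

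(b) The Taylor terms of order greater than $j$ total at most $\epsilon/3$ on $[0,1]$ and at most $2^j\epsilon$ on $|z|\le2$. Apply (a) to the remaining polynomial. ∎

**Proposition 10.** With probability at least $1-e^{-2\lambda^4}$, the event $\mathcal G$ holds and, for all $|z|\le3/2$,
$$\|K^z\|,\ \|M^z\|\le e^{\lambda^5},\qquad\|K^zM^z-g(z)I\|\le e^{-T}.\tag{12}$$
On this event, $M_A\succeq-e^{-\lambda^7}I$.

*Proof.* **Decay of the inverse.** We first show that, for $r\le T$ and $|z|\le2$,
$$\|K^z_{r,W}\|_2\le d^{O(D^2)}(\lambda^{O(1)}\delta)^{kr}.\tag{13}$$

Let $z\in[0,z_0]$, and take $\psi$ from Lemma 6. The expansions of $M_\psi(S)$ and $M^z(S)$ agree for $|\alpha|\le m$. By (3), (4) and weakness, each entry of their difference has second moment at most $2(2/\theta^2)^m+2Td^{-2m}$. Hence $\|M_\psi(S)-M^z(S)\|_2\le d^{-m/5}$. Since
$$K^z(S)-g(z)N(S)=\big(K^z(S)M_\psi(S)-g(z)I\big)N(S),$$
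Lemma 8 gives
$$\big\|1_{\mathcal G}\big(K^z(S)-g(z)N(S)\big)\big\|_2\le d^{-m/10}=d^{-2kT}.$$
The matrix $K^z_{r,W}$ is a signed sum of at most $(2n)^r\le d^{kr/2}$ matrices $K^z(S)$. So Proposition 5 proves (13) for $z\in[0,z_0]$.

On the disc $|z|\le R:=d^{1/8}$, Lemma 8 gives the crude bound
$$\|K^z_{r,W}\|_2\le d^{O(D^2)}d^{kr/2}\le d^{O(D^2)}\delta^{kr}R^{6kr}.$$
This settles $r=0$. For $r\ge1$, apply Lemma 9(b) with $j=6kr$. The loss is $\lambda^{O(kr)}$, which proves (13).

**The product.** Fix $z$ with $|z|\le2$. For $a,b\le T$, let $Q_{a,b,l}$ be the sum of $\Delta K^z(S)\,\Delta M^z(S')$ over all pairs with $|S|=a$, $|S'|=b$ and $|S\cup S'|=l$. Then $K^zM^z=\sum_{a,b,l}Q_{a,b,l}$.

Möbius inversion gives
$$\sum_{S\cup S'=J}\Delta K^z(S)\,\Delta M^z(S')=\Delta(K^zM^z)(J),$$
where the right side refers to the family $S\mapsto K^z(S)M^z(S)$. By Lemma 8, on $\mathcal G$ the terms with $l\le T$ therefore sum to $g(z)I$, up to an error of norm at most $(4n)^Td^{-m/9}\le d^{-T}$.

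For the other terms, let $W$ contain each index independently with probability $t$. Then
$$\mathbb E_W\big[K^z_{a,W}M^z_{b,W}\big]=\sum_lt^l\,Q_{a,b,l}.$$
This is a polynomial in $t$ of degree at most $a+b$. Bound its $L^1$ norm on $[0,1]$ using (11), (13) and Cauchy–Schwarz. Lemma 9(a) then gives
$$\mathbb E\|Q_{a,b,l}\|\le d^{O(D^2)}(\lambda^{O(1)}\delta)^{k(a+b)}.$$
If $l>T$, then $a+b>T$. Since $d^{O(D^2)}=e^{O(\lambda^2)}$, for large $C$ we obtain
$$\mathbb E\big[1_{\mathcal G}\|K^zM^z-g(z)I\|\big]\le e^{-3T},\qquad\mathbb E\|K^z\|+\mathbb E\|M^z\|\le e^{O(\lambda^2)}.$$
By Cauchy's formula, the norm of a holomorphic matrix on $|z|\le3/2$ is at most 4 times its average norm on $|z|=2$. Markov's inequality now gives (12).

**Positivity.** On $[0,1]$ we have $g(z)\ge(1-z)^{D^2}$. Let $z_1=1-e^{-\lambda^8/2}$. On $[0,z_1]$ we get $g(z)\ge e^{-T/2}$, so $M^z$ is invertible by (12). It is real, symmetric and continuous in $z$, and $M^0=I$. Hence $M^{z_1}\succ0$. By (12) and Cauchy's estimate,
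$$\|M^1-M^{z_1}\|\le2e^{\lambda^5}(1-z_1)\le e^{-\lambda^7}.\qquad∎$$

## 7. Proof of Theorem 2

**Truncation.** The tail bound gives $\|h_\ell\|_{L^2(A)}\le\lambda^{O(\ell)}$ for $\ell\le m$. So (3)–(5) show that $\mathcal L_A[1]\to1$ in $L^2$, and that $\|M_A\|_2\le d^{O(D)}$.

Let $A_0$ be $A$ conditioned on $[-\lambda^{10},\lambda^{10}]$. By Cauchy–Schwarz,
$$|\mathbb E_{A_0}h_\ell-\mathbb E_Ah_\ell|\le\lambda^{O(\ell)}e^{-\lambda^9/2}.$$
Let $\omega$ be the $k$-point Gauss quadrature of $\nu$. It is supported in $[-2\sqrt k,2\sqrt k]$, and $h_0,\dots,h_{k-1}$ are orthonormal for it. With $\epsilon=e^{-\lambda^8}$, put
$$A'=(1-\epsilon)A_0+\Big(\epsilon-(1-\epsilon)\sum_{\ell=1}^{k-1}(\mathbb E_{A_0}h_\ell)\,h_\ell\Big)\,\omega .$$
The density multiplying $\omega$ lies in $[0,2\epsilon]$. So $A'$ is a probability law on $[-\lambda^{10},\lambda^{10}]$ that matches $k-1$ moments of $\nu$. Moreover,
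$$|\mathbb E_{A'}h_\ell-\mathbb E_Ah_\ell|\le\epsilon\lambda^{O(\ell)}\qquad(\ell\le m).\tag{14}$$
By (3)–(5), $\|M_A-M_{A'}\|_2\le d^{O(D)}\epsilon$. Hence $\|M_A-M_{A'}\|\le e^{-\lambda^7}$, except with probability at most $e^{-\lambda^7}$.

**(a)** Apply Proposition 10 to $A'$.

**(b)** By (14) and hypercontractivity, $\mathbb E_{A'}p^2\ge\frac12d^{-D}\mathbb E_\nu p^2$ for $\deg p\le D$. A monic $p$ has $\mathbb E_\nu p^2\ge1$. So the recurrence coefficients of $A'$ satisfy $b_1\cdots b_j\ge\frac12d^{-D}$ for $j\le D$. As each is at most $d$, each is at least $\frac12d^{-2D}$.

Thus $g\ge e^{-O(\lambda^3)}$ on all of $[0,1]$. By (12), $M^z$ is invertible on all of $[0,1]$, with $\|(M^z)^{-1}\|\le e^{2\lambda^5}$. Continuity gives $M_{A'}\succeq e^{-2\lambda^5}I$, and so $M_A\succ0$.

**(c)** Let $\mathcal L'=\mathcal L_A+2e^{-\lambda^7}\mathbb E_s$. It is nonnegative on squares on the event $\mathcal E_0$ from (a). Put $\mathcal E=\mathcal E_0\cap\{\mathcal L'[1]\ge1/2\}$ and $\tilde{\mathbb E}=\mathcal L'/\mathcal L'[1]$.

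For fixed $s$, the $w_i$ are independent with law $\nu$. Also, $\mathcal A$ contains every $\alpha$ with $|\alpha|\le2D$. Therefore
$$\mathbb E_x\mathcal L'[F(w)^2]=\mathbb E_{A^{\otimes n}}F^2+2e^{-\lambda^7}\mathbb E_{\nu^{\otimes n}}F^2 .$$
Hypercontractivity gives $\|\mathbb E_sF(w)^2\|_{L^4(x)}\le7^D\,\mathbb E_{\nu^{\otimes n}}F^2$. By Hölder's inequality, the contribution of $\mathcal E_0^c$ to the left side has absolute value at most
$$(\|M_A\|_2+1)\,7^D\,e^{-\lambda^4/4}\,\mathbb E_{\nu^{\otimes n}}F^2\le e^{-\lambda^3}\,\mathbb E_{\nu^{\otimes n}}F^2 .$$
Since $1_{\mathcal E}\tilde{\mathbb E}F(w)^2\le2\cdot1_{\mathcal E_0}\mathcal L'[F(w)^2]$, part (c) follows. ∎

## 8. Exact constraints: proof of Theorem 3

Now $A$ is fixed and has $q$ atoms, so §§4–6 apply to $A$ itself. We have $p=p_q^1$ and $k\le2q$. Let
$$\mathcal I_j=\sum_{i\le n}p(w_i)\,V_{j-q}\subseteq V_j .$$
Each of the next three lemmas holds with probability $1-o(1)$.

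**Lemma 11 (gap).** If $f\in V_D$ is orthogonal to $\mathcal I_D$, then $\|M_Af\|\ge e^{-2\lambda^5}\|f\|$.

*Proof.* Work on the event of Proposition 10. Let $\Pi$ be the projection of $V_D$ onto $\mathcal I_D^\perp$. Choose $c=c(A)\in(0,1/2]$ such that $|b_j(z)|\ge c$ on the disc $|z-1|\le c$ for all $j\le D$ with $j\ne q$. Recall that $b_q(z)=(1-z)\bar b_q$.

In this disc, the only pole of $H_z^{-1}$ is at $z=1$. On $e_\alpha\otimes\varphi$ it has order $\#\{i:\alpha_i\ge q\}$.

For $j\ge q$, the polynomial $p$ divides $p_j^1$. So the remainder of $p_j^z$ modulo $p$ is divisible by $1-z$. It follows that $\Pi\Psi_z(e_\alpha\otimes\varphi)$ vanishes at $z=1$ to at least the order of the pole. By (9), $\Pi K^z/g(z)$ is therefore holomorphic on the disc. Let $K'$ be its value at $z=1$.

On the boundary circle, $|g|\ge c^{D^2}$. By (12) and the maximum principle,
$$\|K'\|\le c^{-D^2}e^{\lambda^5},\qquad\|K'M_A-\Pi\|\le c^{-D^2}e^{-T}\le\tfrac12 .$$
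Applying the second bound to $f$ gives $\|K'\|\,\|M_Af\|\ge\|f\|/2$. ∎

**Lemma 12 (approximate constraints).** $|\mathcal L_A[p(w_i)\chi_U]|\le e^{-2T}$ for all $i$ and all $|U|\le2D-q$.

*Proof.* Write $p(y_i)\sum_{\alpha\in\mathcal A}\xi_\alpha(1)h_\alpha=\sum_\beta\sigma_\beta h_\beta$. Let $\beta'$ be $\beta$ with its $i$-th entry set to zero. Then $\sigma_\beta=0$ unless $\beta'$ is admissible and lies in $\mathcal A$. In that case
$$\sigma_\beta=\xi_{\beta'}(1)\sum_{\ell\le\ell_*}\xi_\ell(1)\,\mathbb E_\nu[p\,h_{\beta_i}h_\ell].$$
Here $\ell_*=m-|\beta'|$ if $|\operatorname{supp}\beta'|<T$, and $\ell_*=0$ otherwise.

If $\beta_i+q\le\ell_*$, the sum equals $\mathbb E_A[p\,h_{\beta_i}]=0$. It also vanishes if $\beta_i>\ell_*+q$. So every surviving $\beta$ is of one of two kinds:

- $|\operatorname{supp}\beta'|=T$ and $\beta_i\le q$;
- $m-q<|\beta|\le m+q$.

In both cases $|\sigma_\beta|\le\lambda^{O(|\beta|)}$. By (3)–(5),
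$$\mathbb E_x\,\mathcal L_A[p(w_i)\chi_U]^2\le(\lambda^{O(1)}\delta)^{2kT}+d^{kT/2}\lambda^{O(m)}(2/\theta^2)^{m-q}\le e^{-6T}.$$
Chebyshev's inequality and a union bound finish the proof. ∎

**Lemma 13 (bounded multipliers).** Every $F\in\mathcal I_{2D}$ can be written as $\sum_ip(w_i)f_i$, with $f_i\in V_{2D-q}$ and $\sum_i\|f_i\|^2\le d^{O(D)}\|F\|^2$.

*Proof.* Let $R_i=(\partial_{u_i}^*)^q$. This is the part of multiplication by $p(w_i)$ that raises the degree by $q$. We have
$$[\partial_u,\partial_{u'}^*]\,\chi_U=\Big(\langle u,u'\rangle-2\sum_{a\in U}u_au_a'\Big)\chi_U .$$
So on $\mathcal G$, with the operators restricted to $V_{2D}$,
$$\|R_if\|^2\ge2^{-q}\|f\|^2,\qquad\|[R_i^*,R_l]\|\le d^{-1/3}\quad(i\ne l).\tag{15}$$
Let $\mathcal C$ be the symmetric block matrix on $(V_{2D})^n$ with blocks $[R_i^*,R_l]$ for $i\ne l$ and zero diagonal blocks.

**Claim: $\|\mathcal C\|\le2/\lambda$ with probability $1-o(1)$.**

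Draw $n_*=d^q$ samples instead of $n$, and let $\mathcal C_*$ be the corresponding matrix. By (1), $n\le\delta^4n_*$. The inequalities defining $\mathcal G$ still hold for all $n_*$ samples with probability $1-o(1)$.

Let $Y$ be the matrix with rows $(\prod_{a\in U}u_{ia})_{|U|=q}$, for $i\le n_*$. Then $\mathbb E\,Y^{\mathsf T}Y=I$, and on $\mathcal G$ each row has squared norm at most 2. We use the matrix Chernoff bound [13]: if independent positive semidefinite $N\times N$ matrices have norm at most 2 and their means sum to at most $I$, then their sum has norm at least $\gamma\ge e$ with probability at most $N(e/\gamma)^{\gamma/2}$. Applied after discarding rows of squared norm above 2, it gives $\|Y\|\le\lambda$ with probability $1-o(1)$. Fix samples with these properties.

Write $\partial_U=\prod_{a\in U}\partial_a$, so that $R_l^*=q!\sum_UY_{lU}\partial_U$. For $f\in V_{2D+q}$,
$$\sum_l\|R_l^*f\|^2\le q!^2\|Y\|^2\sum_{|U|=q}\|\partial_Uf\|^2\le\Lambda\|f\|^2,\qquad\Lambda=\lambda^{O(1)}.$$
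By duality, the block matrix $(R_i^*R_l)_{i,l}$ has norm at most $\Lambda$. So does $(R_lR_i^*)_{i,l}$, because
$$\Big|\sum_{i,l}\langle R_l^*f_i,R_i^*f_l\rangle\Big|\le\sum_{i,l}\|R_l^*f_i\|^2 .$$
Removing the diagonal blocks at most doubles a norm. Hence $\|\mathcal C_*\|\le4\Lambda$.

Keep each index independently with probability $t$, and let $\mathcal C_W$ be the resulting principal submatrix. With $j=\lambda^2$, write
$$\mathbb E_W\operatorname{tr}\mathcal C_W^{2j}=\sum_{l\le2j}F_l\,t^l .$$
Here $F_l$ collects the closed walks that visit exactly $l$ distinct indices. Lemma 9(a) gives $|F_l|\le\lambda^{O(j)}$. Counting walks and using (15) gives
$$|F_l|\le d^{O(D)}\,d^{ql}\,(2j)^{2j}\,d^{-2j/3}.$$
Take $t=\delta$. Use the second bound for $l\le j/(3q)$ and the first for larger $l$. For large $C$,
$$\mathbb E_W\operatorname{tr}\mathcal C_W^{2j}\le\lambda^{O(j)}\big(d^{-j/3}+\delta^{j/(3q)}\big)\le\lambda^{-2j}.$$
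So $\|\mathcal C_W\|\le2/\lambda$ with probability $1-o(1)$. Also $|W|\ge n$ with probability $1-o(1)$. Since $W$ is independent of the samples, the first $n$ kept samples have the original law. This proves the claim.

**Reduction of multipliers.** Let $F=\sum_ip(w_i)f_i$ with $\deg f_i\le j\le2D-q$. Consider the tuples $(\sum_lR_lr_{il})_i$, where the $r_{il}=-r_{li}$ are homogeneous of degree $j-q$. Write the degree-$j$ part of $(f_i)$ as such a tuple plus a tuple $f'=(f_i')$ orthogonal to all of them. Orthogonality means that $R_l^*f_i'=R_i^*f_l'$ for all $i,l$.

Replace $f_i$ by $f_i-\sum_lp(w_l)r_{il}$. By antisymmetry, $F$ is unchanged, and the degree-$j$ part of the multipliers becomes $f'$. So the degree-$(j+q)$ part of $F$ is $\sum_iR_if_i'$. By (15) and the claim,
$$\|F\|^2\ge\Big\|\sum_iR_if_i'\Big\|^2=\sum_i\|R_if_i'\|^2+\langle f',\mathcal Cf'\rangle+\sum_{i\ne l}\|R_l^*f_i'\|^2\ge2^{-q-1}\|f'\|^2 .$$
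The polynomial $F-\sum_ip(w_i)f_i'$ thus has norm at most $d^{O(1)}\|F\|$, and it has multipliers of degree at most $j-1$. Induction on $j$ proves the lemma. ∎

**Proof of Theorem 3.** By Lemmas 12 and 13, $|\mathcal L_A[F]|\le e^{-T}\|F\|$ for all $F\in\mathcal I_{2D}$. Let $\mathcal L^*$ be $\mathcal L_A$ composed with the orthogonal projection of $V_{2D}$ onto $\mathcal I_{2D}^\perp$. Then $\mathcal L^*$ vanishes on $\mathcal I_{2D}$, and $\mathcal L^*[1]=1+o(1)$. Its moment matrix $M^*$ satisfies $\|M^*-M_A\|\le e^{-\lambda^7}$.

The symmetric matrix $M^*$ kills $\mathcal I_D$, so it preserves $\mathcal I_D^\perp$. By Proposition 10, each of its eigenvalues on $\mathcal I_D^\perp$ is at least $-2e^{-\lambda^7}$. By Lemma 11, each has modulus at least $e^{-2\lambda^5}-e^{-\lambda^7}>2e^{-\lambda^7}$. So these eigenvalues are positive, and $M^*\succeq0$.

Therefore $\mathcal L^*/\mathcal L^*[1]$ is a pseudo-expectation of degree $2D$ that satisfies $p(w_i)=0$ for all $i$. This proves Theorem 3, and with it Theorem 1. ∎
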